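\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\mc}{\mathcal}

\title[Hyperbolic surfaces without cusp forms]{Hyperbolic surfaces without cusp forms\\
and microlocal limits of Eisenstein functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic hyperbolic surface of genus one with two cusps has no
cusp forms, so that its Laplacian has only finitely many eigenvalues. This
disproves the Roelcke--Selberg conjecture and establishes the Phillips--Sarnak
conjecture for this Teichm\"uller space, with no hypothesis on multiplicities.
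On these surfaces the Eisenstein functions carry the whole high energy spectrum
and converge microlocally, on average, to the Liouville measure. The proof
continues a family of cusp forms through the boundary of Teichm\"uller space to
surfaces with cone points, which are then collapsed to a flat cylinder.
\end{abstract}

\maketitle
\addtocounter{section}{1}

Dyatlov and Guillarmou~\cite{DG} found the averaged microlocal limits of
generalized eigenfunctions on manifolds with Euclidean or infinite volume
hyperbolic ends, when the trapped set has measure zero. Their argument relies on
the fact that these functions exhaust the spectrum at high energy (assumption
(A2) of that paper), which turns an average over them into a trace.

For hyperbolic surfaces of finite area this can fail badly. On a congruence
surface, most of the spectrum consists of $L^2$ eigenfunctions embedded in the
continuum. The Roelcke--Selberg conjecture predicts infinitely many such
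eigenfunctions on \emph{every} surface of finite area. Phillips and Sarnak
conjectured on the contrary that, apart from cases with a forced symmetry, a
generic surface has only finitely many; see~\cite{PS,Sa}. We prove their
prediction for twice punctured tori.

\smallsection{Cusp forms and Eisenstein functions}
Let $M$ be a complete noncompact hyperbolic surface of finite area and $\Delta$
its nonnegative Laplacian. Each cusp has the form $\{y>y_*\}/(x\sim x+1)$ with
metric $(dx^2+dy^2)/y^2$. The \emph{constant term} of a function $u$ in this cusp
is $\int_0^1u(x,y)\,dx$. A \emph{cusp form} is a nonzero $L^2$ eigenfunction all
of whose constant terms vanish. There are finitely many eigenvalues below $1/4$,
and every $L^2$ eigenfunction with eigenvalue at least $1/4$ is a cusp form. The
continuous spectrum is described by the Eisenstein functions $E_j(t)$, one for
each cusp, with $\Delta E_j=(1/4+t^2)E_j$; see~\cite{Iw}.

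\smallsection{Absence of cusp forms}
Let $\mc T_{1,2}\simeq\mathbb R^4$ be the Teichm\"uller space of surfaces of
genus one with two cusps, in Fenchel--Nielsen coordinates.

\begin{theo}\label{t:main}
The set of $M\in\mc T_{1,2}$ which have a cusp form is meagre and has Lebesgue
measure zero. For every other $M\in\mc T_{1,2}$, the Laplacian has finitely many
eigenvalues, and none in $[1/4,\infty)$.
\end{theo}

In particular the Roelcke--Selberg conjecture is false. The exceptional set is
not empty: a reflection preserving both cusps produces infinitely many odd cusp
forms.

\smallsection{Microlocal limits}
For a compactly supported pseudodifferential operator $A$ of order zero, with
principal symbol $\sigma_A$, put
$\mc W_t(A)=\sum_j\langle AE_j(t),E_j(t)\rangle$. Let $\mu_L$ be the Liouville
measure on $S^*M$, normalized to project to the area. Fix
$0\le\chi\in C_0^\infty(M)$ of integral one and put $w(t)=\mc W_t(\chi)$.
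Combined with a theorem of Zelditch~\cite{Ze}, Theorem~\ref{t:main} gives a
finite area counterpart of~\cite[Theorem~1]{DG}.

\begin{theo}\label{t:limits}
For $M\in\mc T_{1,2}$ outside the exceptional set of Theorem~\ref{t:main}, we
have $\int_0^Tw(t)\,dt\sim T^2/2$ as $T\to\infty$, and for every $A$
\[
\frac1{\int_0^Tw(t)\,dt}\int_0^T
\bigg|\frac{\mc W_t(A)}{w(t)}-\int_{S^*M}\sigma_A\,d\mu_L\bigg|\,w(t)\,dt\to0 .
\]
\end{theo}

\smallsection{Previous works}
Selberg showed that cusp forms on congruence surfaces obey Weyl's law. Colin de
Verdi\`ere~\cite{CdV} proved that they disappear under generic perturbations of
the metric, which however destroy constant curvature. Phillips and
Sarnak~\cite{PS} gave a criterion for a cusp form to dissolve under a deformation
in Teichm\"uller space. Luo~\cite{Lu} deduced the generic failure of Weyl's law,
and Wolpert~\cite{W1,W2} studied the disappearance of cusp forms by pinching.
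Their conclusions require unproved bounds on eigenvalue multiplicities.
Judge~\cite{J1} studied the question by varying cone angles.

The closest unconditional result is due to Hillairet and Judge~\cite{HJ}: a
generic hyperbolic triangle with one cusp has no nonconstant Neumann
eigenfunction. Generic triangles do not tile the plane, and their doubles keep
the odd cusp forms. To our knowledge, no hyperbolic surface of finite area was
known to have only finitely many cusp forms. We borrow from~\cite{HJ} the idea
of collapsing a polygon to a separable limit, but do not use their theorem.

Zelditch's quantum ergodicity theorem~\cite{Ze} treats cusp forms and Eisenstein
functions together, and says nothing about the latter when the former dominate.
Limits of individual Eisenstein functions were found in~\cite{LS,Ja} for the
modular surface, in~\cite{Dy} at complex energies, and in~\cite{GN,In} in
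infinite volume.

\section{Outline of the proofs}

Along an analytic curve of surfaces, cusp forms either occur at countably many
points or persist along the whole curve. It is therefore enough to find one
surface without them. We assume that there is none and follow a persistent
eigenvalue.

The only degeneration available in Teichm\"uller space is to pinch closed
geodesics. When one of them has length $\ell\to0$, the eigenvalue stays bounded,
and in the limit one meets an eigenspace of unknown dimension. We go past this
limit. The metric near the geodesic depends on $\ell^2$, and setting
$\ell^2=-\theta^2$ turns the collar into two cones of angle $\theta$.

The spectral problem is not analytic at $\ell=0$. However, if the zero Fourier
mode of the collar is left free, the problem is exponentially close to one which
is holomorphic in $\theta$ on a sector of opening greater than $\pi$. Functions
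arising from the latter problem either vanish identically or behave like powers
of $\theta$. The condition on the zero mode depends on $\log\ell$, and is
incompatible with the second alternative. This forces the cone surfaces to have
cusp forms too.

The cone angle can now be increased to $2\pi$. The area tends to zero, and after
rescaling the surface converges to a flat cylinder. The cusp forms converge to
one of a few explicit functions. The vanishing of their constant terms becomes an
explicit equation, which is false for a generic position of the cone points.

\subsection{Other possible geometries}
Every twice punctured torus has an involution exchanging the cusps, so
Theorem~\ref{t:main} also gives lattices of signature $(0;2,2,2,2,\infty)$
without cusp forms. The proof uses this involution and the collapse to a
cylinder. We do not prove the Phillips--Sarnak conjecture for other topological
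types, and we do not exhibit an explicit surface.

\subsection{Structure of the paper}
Section~\ref{s:prelim} introduces the surfaces and the tools.
Section~\ref{s:pinch} passes from short geodesics to cone points, and
Section~\ref{s:collapse} treats the collapse. The theorems are deduced in
Section~\ref{s:proofs}. We write $\kappa_n=2\pi|n|$, and $c,C$ are positive
constants which may change from line to line.

\section{Preliminaries}\label{s:prelim}

\subsection{Analytic families}
From now on surfaces may have cone points. Put
$Q(u,v)=\int\langle\nabla u,\nabla v\rangle$ and $G(u,v)=\int uv$. Eigenfunctions
are understood weakly in $H^1$, and cusp forms are taken to be real.

A family $M_\tau$, with $\tau$ in an open interval, is \emph{analytic} if locally
in $\tau$ it has a \emph{trivialization}. By this we mean bi-Lipschitz
identifications with a fixed surface, of the form $(x,y)\mapsto(x,c(\tau)y)$ high
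in each cusp, under which the metric is a real analytic function of $\tau$ with
values in $L^\infty$.

Lines in Fenchel--Nielsen coordinates are analytic families. So are surfaces glued
from Lipschitz polygons whose sides and side pairings vary analytically:
parametrize the sides compatibly with the pairings, and extend the displacement
of the boundary by a fixed linear extension operator.

\begin{lemm}\label{l:branch}
Suppose that uncountably many members of an analytic family have a cusp form. Then
there is an analytic function $\la(\tau)$ on the whole interval such that each
$M_\tau$ has a cusp form $u$ with eigenvalue $\la(\tau)$. Given $\tau$ and a
trivialization, $u$ can be chosen so that
\begin{equation}\label{e:HF}
G(u,u)=1,\qquad \dot\la=\dot Q(u,u)-\la\,\dot G(u,u).
\end{equation}
If the family has an isometric involution $J$ respected by the trivializations,
we can also require $u\circ J=\sigma u$ for a fixed $\sigma\in\{\pm1\}$.
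\end{lemm}

\begin{proof}
Work on a subinterval with a trivialization, of the stated form for $y>y_*/2$.
Let $\mc V\subset H^1$ consist of the functions whose constant terms vanish for
$y>y_*$. It embeds compactly in $L^2$, see~\cite{CdV}. By the Kato--Rellich
theorem~\cite[Chapter~VII]{Ka}, the eigenvalues and a complete system of
eigenfunctions of $Q_\tau=\la G_\tau$ on $\mc V$ can be chosen analytic in $\tau$.

Group together the eigenfunctions which have the same eigenvalue function. Outside
a countable set of $\tau$, each eigenspace is spanned by one group. Cusp forms
are the eigenfunctions whose constant terms also vanish for $y_*/2<y<y_*$. The
span of a group contains one exactly when the Gram determinant of these
restricted constant terms is zero. This determinant is analytic in $\tau$. Hence
an eigenvalue function which belongs to a cusp form for uncountably many $\tau$
does so for all $\tau$. The same alternative continues such a function from one
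subinterval to any overlapping one.

For~\eqref{e:HF}, take normalized cusp forms $u'$ at parameters $\tau'\to\tau$. A
subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a normalized
cusp form $u$. Subtract $Q_\tau(u',u)=\la(\tau)G_\tau(u',u)$ from the same
identity at $\tau'$, divide by $\tau'-\tau$, and pass to the limit. For the last
statement, work in the two eigenspaces of $J$ separately.
\end{proof}

\subsection{Cone points, cusps and short geodesics}\label{s:family}
Fix an irrational $a\in(0,1/2)$ and put $x_0=-a$, $x_1=a$, $x_2=1-a$. Given
$y_0=y_2>0$ and $y_1>0$, let $z_j=x_j+iy_j\in\mathbb H$. For $j=1,2$, let $e_j$ be
the geodesic segment from $z_{j-1}$ to $z_j$ and $\iota_j$ the rotation by $\pi$
about its midpoint. Let $\Omega\subset\mathbb H/\mathbb Z$ be the region above
$e_1\cup e_2$.

Take two copies of $\Omega$, and glue $e_j$ in one copy to $e_j$ in the other by
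$\iota_j$. The result is a sphere with two cusps and two cone points of the same
angle. We denote it by $Y(\omega,\rho)$, where
\[
\omega=y_0y_1,\qquad \rho=y_1/y_0 .
\]
Exchanging the copies is an isometry $J$. A function with $u\circ J=\sigma u$ is
the same as a function on $\Omega$ with $u\circ\iota_j=\sigma u$ on $e_j$.

Explicitly, $\iota_j(z)=c_j-R_j^2/(z-c_j)$ with
\begin{equation}\label{e:iota}
c_j=\frac{x_{j-1}y_j+x_jy_{j-1}}{y_0+y_1},\qquad
R_j^2=\omega+\frac{\rho}{(1+\rho)^2}(x_j-x_{j-1})^2 .
\end{equation}
The side $e_j$ lies on the circle $y^2+(x-x_{j-1})(x-x_j)=L_j(x)$, where $L_j$ is
affine and takes the values $y_{j-1}^2,y_j^2$ at $x_{j-1},x_j$. Moreover,
\begin{equation}\label{e:dist}
\sqrt\omega\,\cosh d(z,z_j)=\frac{\sqrt\omega}{y_j}\cdot
\frac{(x-x_j)^2+y^2+y_j^2}{2y}.
\end{equation}
We have $y_0^2=\omega/\rho$ and $y_1^2=\omega\rho$, while $c_j$ and
$\sqrt\omega/y_j$ depend only on $\rho$. Thus, for fixed $\rho$, the sides, the
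pairings and the functions~\eqref{e:dist} extend analytically through $\omega=0$,
together with the identities among them.

For $\omega=0$ the vertices are ideal, and $Y(0,\rho)$ has two \emph{new} cusps
besides the two \emph{original} ones. For small $\omega<0$ we cut off each corner
along the geodesic on which~\eqref{e:dist} vanishes, and obtain two geodesic
boundary components.

In all three cases the corners glue to two annuli, exchanged by $J$. On each of
them the metric is
\begin{equation}\label{e:collar}
\frac{d\alpha^2}{\alpha^2-\nu}+(\alpha^2-\nu)\,d\phi^2,\qquad
\phi\in\mathbb R/\mathbb Z .
\end{equation}
Here $\alpha$ is~\eqref{e:dist} multiplied by the positive analytic factor
$\Theta(\omega)$ which makes the period of $\phi$ equal to one, and
$\nu=\Theta^2\omega$. We use $\nu$ in place of $\omega$ near $0$.

If $\nu=\theta^2>0$, the cone angle is $\theta$. If $\nu=-\ell^2<0$, the boundary
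geodesics have length $\ell$. In the latter case we glue them so that the annuli
form one collar, with metric~\eqref{e:collar} for $\alpha$ of either sign and
with $J(\alpha,\phi)=(-\alpha,-\phi)$. This gives a twice punctured torus
$M_\ell\in\mc T_{1,2}$.

Writing $\nu=\theta^2$ and $\alpha=\theta\coth(\theta\zeta)$
turns~\eqref{e:collar} into
\[
V_\theta(\zeta)\,(d\zeta^2+d\phi^2),\qquad
V_\theta(\zeta)=\frac{\theta^2}{\sinh^2(\theta\zeta)},\qquad V_0(\zeta)=\zeta^{-2}.
\]
For $\theta\ge0$ the cone point or cusp is at $\zeta=\infty$. For $\theta=i\ell$
the closed geodesic is at $\zeta=\pi/(2\ell)$.

Cut off the annuli along a fixed small level of $\alpha$, or a fixed large level
of $\zeta$, and call the rest the \emph{core}. It is glued from polygons which
vary analytically. Hence the cores form an analytic family for $\nu$ in a
neighborhood of $0$, with a trivialization which commutes with $J$ and preserves
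$\phi$ on the boundary.

\begin{lemm}\label{l:eis}
There is $\rho_0>1$ with the following property. For $1<\rho<\rho_0$ and
$\sigma=\pm1$ there is $\la_*<0$ such that $u=0$ is the only solution of
$\Delta u=\la_*u$, $u\circ J=\sigma u$ on $Y(0,\rho)$ which is square integrable
with zero constant terms in the original cusps, and whose nonzero Fourier modes
decay in the new cusps.
\end{lemm}

\begin{proof}
Let $\la_*=s(1-s)$ with $s>1$. In a new cusp the constant term of $u$ is
$A\zeta^s+B\zeta^{1-s}$. Let $E$ be the Eisenstein series of this cusp plus
$\sigma$ times its pullback by $J$. Then $u-AE$ is in $L^2$ and has a negative
eigenvalue, so $u=AE$. The constant term of $E$ in an original cusp is
\[
\sqrt\pi\,\frac{\Gamma(s-1/2)}{\Gamma(s)}\,y^{1-s}
\sum_{\mc B}\pm(\diam\mc B)^s .
\]
The sum is over the horoballs covering the new cusps, modulo translation by
$\mathbb Z$. If there is a unique largest horoball, this is nonzero for large
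$s$, and then $A=0$.

For $\rho=1$, the side $e_j$ is the isometric circle $|z-c_j|=R_j$. So $\iota_j$
strictly enlarges any horoball based in $(x_{j-1},x_j)$, and the largest
horoballs are exactly those at $x_0$ and $x_1$. As $\rho\to1$, the surfaces are
bi-Lipschitz to $Y(0,1)$ with constant tending to one. The diameters are
determined by distances between horoballs, which form a discrete set. Hence for
$\rho$ near $1$ the largest horoball is still one of these two.
By~\eqref{e:dist} their diameters have ratio $\rho\ne1$.
\end{proof}

\subsection{A quasianalytic class}
For small $\theta_0>0$ let
\[
S=\{0<|\theta|<\theta_0,\ |\arg\theta|<2\pi/3\}.
\]
We call a quantity \emph{exponentially small} if it is $O(e^{-c/|\theta|})$. Let
$\mc Q$ be the algebra of bounded holomorphic functions $f$ on $S$ such that
$f(\theta)-f(-\theta)$ is exponentially small on $S\cap(-S)$. We allow
$\theta_0$ to be decreased.

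\begin{lemm}\label{l:qa}
If $f\in\mc Q$ is not identically zero, then $f(i\ell)=f_*\ell^N(1+O(\ell))$ as
$\ell\to0+$, for some $f_*\ne0$ and some integer $N\ge0$.
\end{lemm}

\begin{proof}
We use two classical results, see~\cite{LR}. By the Ramis--Sibuya theorem, bounded
holomorphic functions on sectors covering a punctured disc, with exponentially
small differences on the overlaps, have a common asymptotic power series of
Gevrey order one on proper subsectors. We apply this to $f(\theta)$ on $S$ and
$f(-\theta)$ on $-S$. By Watson's lemma, a function whose Gevrey order one
expansion is zero on a sector of opening greater than $\pi$ vanishes
identically. So the series of $f$ has a first nonzero term.
\end{proof}

\section{From short geodesics to cone points}\label{s:pinch}

Fix $\rho\in(1,\rho_0)$, and assume in this section that $M_\ell$ has a cusp form
for every small $\ell>0$. Lemma~\ref{l:branch} provides a sign $\sigma$, an
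analytic function $\la(\ell)$ and cusp forms $u=u_\ell$. A surface of genus one
has no cusp form with eigenvalue at most $1/4$, by Huxley and Otal~\cite{Hu,Ot}.
Thus $\la(\ell)>1/4$.

\subsection{The eigenvalue stays bounded}
Statements of the following kind go back to Wolpert~\cite{W1} and
Judge~\cite{J2}. We give a direct proof.

\begin{prop}\label{l:bounded}
As $\ell\to0$, $\la(\ell)$ has a finite limit $\la_0\ge1/4$.
\end{prop}

\begin{proof}
Trivialize the collar $\mc C=\{|\alpha|\le\alpha_0\}$ by $(\alpha,\phi)$. Its area
form $d\alpha\,d\phi$ does not depend on $\ell$, and the metric on the core is
analytic in $\ell^2$. Put $\alpha=\ell\sinh r$, so that the metric on $\mc C$ is
$dr^2+\ell^2\cosh^2r\,d\phi^2$, and let
$\nabla^\perp=(\ell\cosh r)^{-1}\pl_\phi$. Then~\eqref{e:HF} gives
\begin{equation}\label{e:HF1}
\ell\dot\la=2\int_{\mc C}\sech^2r\,\big(|\pl_ru|^2-|\nabla^\perp u|^2\big)
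+O(\ell^2\la).
\end{equation}
For $F=\ell^2\la$ this reads $\ell\dot F=2F\delta+O(\ell^2F)$, where
\[
\la\delta:=\int_{M_\ell\setminus\mc C}|\nabla u|^2+
\int_{\mc C}\big((1+\sech^2r)|\pl_ru|^2+\tanh^2r\,|\nabla^\perp u|^2\big)\ge0 .
\]
Hence $\log F+C\ell^2$ is increasing, and $F$ has a limit $F_0\in[0,\infty)$.

\emph{Step 1: $F_0=0$.} Suppose that $F_0>0$. Let $u_n(r)$, $n\ne0$, be the
Fourier coefficients of $u$ in $\phi$. With the measure $dA=\ell\cosh r\,dr$, put
\[
m_n=\int_{-1}^1|u_n|^2\,dA,\qquad
\delta_n=\int_{-2}^2\big(\ell^2|u_n'|^2+n^2r^2|u_n|^2\big)\,dA .
\]
Since $\la$ is comparable to $\ell^{-2}$ and $\int|\nabla u|^2=\la$, we have
\begin{equation}\label{e:sum}
\sum\delta_n\le C\delta,\qquad 1\le C\sum n^2m_n+C\delta .
\end{equation}
Let $\chi\in C_0^\infty(-2,2)$ be real and equal to $1$ on $[-1,1]$.

If $\kappa_n^2>F_0$, multiply the equation for $u_n$ by $\chi^2\bar u_n$ to get
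\[
\int\big(\kappa_n^2-F-\kappa_n^2\tanh^2r\big)\chi^2|u_n|^2\,dA
\le\ell^2\int\chi'^2|u_n|^2\,dA .
\]
As $\kappa_n^2-F\ge cn^2$ for small $\ell$, this gives $n^2m_n\le C\delta_n$.

For the finitely many other $n$, the identity
$\int\chi^2|u_n|^2dr=-\int r(\chi^2|u_n|^2)'dr$ and Cauchy--Schwarz give
$m_n\le C\delta_n/\ell$. By~\eqref{e:sum} we get $\delta\ge c\ell$. Integrating the
equation for $F$ shows that
\[
D:=F-F_0\ge c\ell .
\]

We can now improve the bound for $\kappa_n^2\le F_0$. The function
\[
\mc E(r)=\ell^2\cosh^2r\,|u_n'|^2+(F\cosh^2r-\kappa_n^2)|u_n|^2
\]
satisfies $\mc E'=F(\cosh^2r)'|u_n|^2$, so it increases with $|r|$ on each side of
$0$. Also $\mc E\ge(F_0r^2+D)|u_n|^2$. Therefore
\[
m_n\le C\int_{-1}^1\frac{dr}{F_0r^2+D}\int_{1\le|r|\le2}\mc E\,dA
\le C\delta_n/\sqrt D .
\]
Now~\eqref{e:sum} gives $\delta\ge c\sqrt D$, and so $\ell\dot D\ge c\sqrt D$ for
small $\ell$. This implies $\sqrt{D(\ell_1)}\ge c\log(\ell_1/\ell)$ for a fixed
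$\ell_1$ and all $\ell<\ell_1$, which is impossible.

\emph{Step 2.} Bochner's formula gives $\int|\nabla^2u|^2=\la^2+\la$. One component
of $\nabla^2u$ on $\mc C$ is $(\nabla^\perp)^2u+\tanh r\,\pl_ru$, so
$\int_{\mc C}|(\nabla^\perp)^2u|^2\le C\la^2$. By Wirtinger's inequality in $\phi$,
\[
\int_{\mc C}\sech^2r\,|\nabla^\perp u|^2
\le C\ell^2\int_{\mc C}|(\nabla^\perp)^2u|^2\le C\ell^2\la^2 .
\]
By~\eqref{e:HF1}, $\dot\la\ge-C\ell\la^2$, so $1/\la-C\ell^2$ increases as $\ell$
decreases. It equals $\ell^2(1/F-C)$, which is positive for small $\ell$ by
Step~1. Hence $1/\la$ has a positive limit.
\end{proof}

\subsection{The nonzero modes for complex angles}
On the annuli, the $n$th Fourier coefficient of an eigenfunction solves
\begin{equation}\label{e:ode}
f''=(\kappa_n^2-\la V_\theta(\zeta))f .
\end{equation}
Fix $\Lambda>\max(\la_0,|\la_*|)$ and put $\zeta_\theta=1/(10|\theta|)$.

\begin{lemm}\label{l:jost}
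Take $\zeta_0$ large and then $\theta_0$ small. For $\theta\in S\cup\{0\}$,
$|\la|<\Lambda$ and $n\ne0$, equation~\eqref{e:ode} has a solution
$f_n=e^{-\kappa_n\zeta}w_n$ with
\[
|w_n-1|+|w_n'|\le1/2\quad\text{on }[\zeta_0,\zeta_\theta].
\]
For $\theta\ge0$ it is the solution which decays as $\zeta\to\infty$. The function
$b_n(\theta,\la)=-f_n'(\zeta_0)/f_n(\zeta_0)$ is holomorphic in $\theta\in S$ and
$\la$. Uniformly in $n$ and $\la$, we have $|b_n-\kappa_n|\le1$, $b_n\in\mc Q$,
and $b_n(\theta,\la)\to b_n(0,\la)$ as $\theta\to0$.
\end{lemm}

\begin{proof}
Let $\beta=\arg\theta$. Consider the rays $\zeta'=\zeta+se^{-i\beta/2}$, $s\ge0$,
starting at $\zeta\in[\zeta_0,\zeta_\theta]$. On them,
\[
\operatorname{Re}\zeta'\ge\zeta+s/2,\qquad
\operatorname{Re}(\theta\zeta')\ge|\theta|s/2-1/10 .
\]
So either $|\theta\zeta'|\le2$ or
$\operatorname{Re}(\theta\zeta')\ge|\theta\zeta'|/4$. In both cases
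$|V_\theta(\zeta')|\le C|\zeta'|^{-2}$. The integral of $|V_\theta|$ over each ray
is thus at most $C/\zeta_0$. On the union of the rays, we solve
\[
w_n(\zeta)=1-\la\int_\zeta^{\infty e^{-i\beta/2}}
\frac{1-e^{-2\kappa_n(\zeta'-\zeta)}}{2\kappa_n}\,V_\theta(\zeta')w_n(\zeta')\,d\zeta'
\]
by iteration. The derivative of the solution is
$w_n'=\la\int e^{-2\kappa_n(\zeta'-\zeta)}V_\theta w_n\,d\zeta'$. Hence
$e^{-\kappa_n\zeta}w_n$ solves~\eqref{e:ode}, and
$|w_n-1|+|w_n'|\le C\Lambda/\zeta_0$.

By Cauchy's theorem a small rotation of the rays does not change $w_n$, which
proves holomorphy in $\theta$. For $\theta=0$ any of these directions may be used,
and the limit $\theta\to0$ follows by dominated convergence.

Finally, $V_\theta=V_{-\theta}$. If $\pm\theta\in S$, the two solutions solve the
same equation. Comparing their Wronskian at $\zeta_0$ and at $\zeta_\theta$ gives
$|b_n(\theta,\la)-b_n(-\theta,\la)|\le Ce^{-2\kappa_n(\zeta_\theta-\zeta_0)}$.
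\end{proof}

\subsection{Continuation through the cusp}

\begin{prop}\label{l:cone}
Under the assumption of this section, $Y(\omega,\rho)$ has a cusp form for every
$\omega>0$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:branch}, it is enough to treat small $\omega$.

\emph{Step 1: a holomorphic family.} Cut the core at $\zeta=\zeta_0$ and
trivialize it. Let $\mc V$ be the space of complex $H^1$ functions on the core
with $u\circ J=\sigma u$ whose constant terms in the original cusps vanish for
$y>y_*$. Let $\mc V^+$ be spanned by $\mc V$ and one more function of the same
parity, which depends only on $y$, is supported near $y=y_*$, and is nonzero
there. A function in $\mc V$ which solves the eigenvalue equation against
$\mc V^+$ solves it across $y=y_*$ as well, and has zero constant terms.

Let $Q_\nu,G_\nu$ be one half of the forms $Q,G$ on the core. They extend
holomorphically to small complex $\nu$. Let $u_n$ denote the Fourier coefficients
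of $u$ on one of the two boundary circles. Define
$\mc A(\theta,\la):\mc V\oplus\mathbb C\to(\mc V^+)'$ by
\[
\langle\mc A(\theta,\la)(u,\xi),v\rangle=Q_{\theta^2}(u,v)-\la G_{\theta^2}(u,v)
+\sum_{n\ne0}b_n(\theta,\la)u_nv_{-n}-\xi v_0 .
\]
For $\theta\ge0$, an element of the kernel extends to the annuli as a solution
whose nonzero modes decay and whose zero mode has Cauchy data $(u_0,\xi)$ at
$\zeta_0$.

By Lemma~\ref{l:jost}, $\mc A$ is holomorphic in $(\theta,\la)$, belongs to $\mc Q$
in operator norm, and tends to $\mc A(0,\la)$ as $\theta\to0$. The latter operator
is Fredholm of index zero. Indeed, on $\mc V\times\mc V$ it is a compact
perturbation of a coercive form, and we have added one dimension on each side. By
Lemma~\ref{l:eis} it is invertible at $\la_*$, and hence for all $|\la|<\Lambda$
outside a discrete set.

\emph{Step 2: an approximate kernel.} Let $\theta=i\ell$ and $\la=\la(\ell)$, and
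take the cusp form $u$ on $M_\ell$. On the collar
$\zeta_0\le\zeta\le\pi/\ell-\zeta_0$ we have $\la V_\theta<1$. So $|u_n(\zeta)|^2$
is convex for $n\ne0$. By the symmetry $J$ it takes the same value at both ends.
Hence $|u_n(\zeta)|\le|u_n(\zeta_0)|$, and by~\eqref{e:ode} also
$|u_n'(\zeta_\theta)|\le C\kappa_n^2|u_n(\zeta_0)|$. Comparing the Wronskian of
$u_n$ and $f_n$ at $\zeta_0$ and $\zeta_\theta$ gives
\[
|u_n'(\zeta_0)+b_nu_n(\zeta_0)|\le
C\kappa_n^2e^{-\kappa_n(\zeta_\theta-\zeta_0)}|u_n(\zeta_0)| .
\]
Let $U=(u|_{\rm core},u_0'(\zeta_0))$, which is nonzero by unique continuation.
Then
\begin{equation}\label{e:approx}
\|\mc A(i\ell,\la(\ell))U\|\le Ce^{-c/\ell}\|U\| .
\end{equation}

The zero mode of $u$ is a multiple of the nonzero real solution $g$ of
$g''=-\la V_\theta g$ which has parity $\sigma$ about the closed geodesic. Choose
a unit vector $(A(\ell),B(\ell))$, continuous in $\ell$, with
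$Ag(\zeta_0)+Bg'(\zeta_0)=0$. Then $U=(u,\xi)$ also satisfies $Au_0+B\xi=0$.

\emph{Step 3: a resultant.} By~\eqref{e:approx},
$p=\dim\ker\mc A(0,\la_0)\ge1$. Choose operators $R_\pm$ of rank $p$ such that
\[
\begin{pmatrix}\mc A&R_-\\R_+&0\end{pmatrix}^{-1}
=\begin{pmatrix}X&X_+\\X_-&Z\end{pmatrix}
\]
exists at $(0,\la_0)$, and hence for small $\theta$ and $\la$ in a small closed
disc about $\la_0$. Here $Z$ is a $p\times p$ matrix, $X_+$ maps $\ker Z$
isomorphically onto $\ker\mc A$, and
\[
U=X\mc AU+X_+R_+U,\qquad ZR_+U=-X_-\mc AU .
\]
Let $\mathbf d,\mathbf n$ be the row vectors which give the components $u_0,\xi$
of $X_+$. Let $D_i$, respectively $N_i$, be the determinant of $Z$ with its $i$th
row replaced by $\mathbf d$, respectively $\mathbf n$. Up to sign, the maximal
minors of
\begin{equation}\label{e:matrix}
\begin{pmatrix}Z\\A\mathbf d+B\mathbf n\end{pmatrix}
\end{equation}
are $\det Z$ and the $AD_i+BN_i$. By Step~2, the vector $R_+U$ has norm comparable
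to $\|U\|$, and its image under~\eqref{e:matrix} is exponentially small in
comparison. So all these minors are exponentially small at $\theta=i\ell$,
$\la=\la(\ell)$, $(A,B)=(A(\ell),B(\ell))$.

By Step~1 we may shrink the disc so that the only zero of $\det Z(0,\cdot)$ in it
is $\la_0$, of some order $m$. For small $\theta$, let
$\la_1(\theta),\dots,\la_m(\theta)$ be the zeros of $\det Z(\theta,\cdot)$. One of
the $\la_j(i\ell)$ is exponentially close to $\la(\ell)$. For
$\mathbf s\in\mathbb C^p$ put
\[
R(\theta;A,B,\mathbf s)=\prod_{j=1}^m\sum_{i=1}^p
s_i\,(AD_i+BN_i)(\theta,\la_j(\theta)).
\]
This is a polynomial in $A,B,\mathbf s$. Its coefficients are symmetric in the
zeros. By the argument principle they are polynomials in contour integrals in
$\la$ of functions in $\mc Q$, and so they lie in $\mc Q$. For fixed $\mathbf s$,
\begin{equation}\label{e:Rsmall}
R(i\ell;A(\ell),B(\ell),\mathbf s)=O(e^{-c/\ell}).
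\end{equation}
The elementary symmetric functions of the $\la_j-\la_0$ also lie in $\mc Q$ and
tend to zero. Lemma~\ref{l:qa} therefore gives
\begin{equation}\label{e:rate}
\la(\ell)=\la_0+O(\ell^{1/m}).
\end{equation}

\emph{Step 4: $R$ vanishes identically.} Otherwise fix $\mathbf s$ for which it
does not. By Lemma~\ref{l:qa},
\[
R(i\ell;A,B,\mathbf s)=\ell^N\big(R_*(A,B)+O(\ell)\big),
\]
where $R_*\ne0$ is homogeneous of degree $m$. By~\eqref{e:Rsmall},
$R_*(A(\ell),B(\ell))=O(\ell)$. By continuity, the point $(A(\ell):B(\ell))$ of the
projective line converges to a root of $R_*$ at the rate $O(\ell^{1/m})$.

Return to the coordinate $r$. The circle $\zeta=\zeta_0$ is $r=L$, where
$\cosh L=1/\sin(\ell\zeta_0)$, and $\pl_\zeta=-\ell\cosh r\,\pl_r$. The function
$h=\sqrt{\cosh r}\;g$ solves
\[
h''=\big(\tfrac14\sech^2r+\tfrac14-\la\big)h,\qquad
(h(0),h'(0))=(1,0)\text{ or }(0,1),
\]
after normalization. The map from $(g:\pl_\zeta g)$ to $(h:h')$ at $r=L$ converges
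at the rate $O(\ell^2)$ to an invertible one. So $(h(L):h'(L))$ converges
exponentially fast as $L\to\infty$.

Let $h_0$ solve the same problem with $\la=\la_0$. As $\la_0\ge1/4$, solutions of
this equation grow at most linearly. By~\eqref{e:rate}, $h-h_0=O(e^{-cL})$ in
$C^1[0,L]$. There are two cases.
\begin{itemize}
\item If $\la_0=1/4+t_0^2$ with $t_0>0$, then $h_0$ is asymptotic in $C^1$ to a
nonzero solution of $h''=-t_0^2h$. So $(h(L):h'(L))$ has no limit.
\item If $\la_0=1/4$, then $h_0$ is positive and strictly convex for $r>0$, and
$h_0'$ has a positive limit. So $h'(L)/h(L)\sim1/L$.
\end{itemize}
Both contradict exponential convergence.

\emph{Step 5.} Let $\theta>0$ be small. Since $R(\theta;\cdot)$ is the zero
polynomial, one of its factors is zero. Thus for some $j$, all the $D_i$ and $N_i$
vanish at $(\theta,\la_j(\theta))$, as does $\det Z$. The matrix~\eqref{e:matrix}
then has a nontrivial kernel for \emph{every} $(A,B)$.

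Choose $(A,B)$ to annihilate the Cauchy data at $\zeta_0$ of the solution of
$g''=-\la_j(\theta)V_\theta g$ which is bounded as $\zeta\to\infty$. The
corresponding element of $\ker\mc A$ extends over the cones with finite energy.
It is a nonzero $H^1$ eigenfunction with zero constant terms. Its eigenvalue is
therefore real, and its real or imaginary part is a cusp form.
\end{proof}

\section{Collapse to a cylinder}\label{s:collapse}

For $b>0$ and small $\eps>0$, let $Y_\eps$ be the surface of
Section~\ref{s:family} with
\[
y_0=\eps^{-1}-b,\qquad y_1=\eps^{-1}+b .
\]

\begin{prop}\label{l:collapse}
For all but countably many $b>0$, there are arbitrarily small $\eps$ for which
$Y_\eps$ has no cusp form.
\end{prop}

\begin{proof}
Suppose that $Y_\eps$ has a cusp form for every small $\eps$, and take $\sigma$,
$\la(\eps)$ and $u$ from Lemma~\ref{l:branch}. We work on $\Omega$ in the
coordinates $x$ and $H=y-\eps^{-1}$, with the Euclidean gradient and measure. The
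equation becomes
\[
-u_{xx}-u_{HH}=\mu Wu,\qquad \mu=\eps^2\la,\qquad W=(1+\eps H)^{-2},
\]
and we normalize $\int_\Omega Wu^2=1$.

In these coordinates the sides and pairings are analytic at $\eps=0$. In the
limit, $e_1$ and $e_2$ are the straight segments joining $(-a,-b)$, $(a,b)$ and
$(1-a,-b)$. Both pairings become $(x,H)\mapsto(-x,-H)$ on the cylinder
$\mathbb R/\mathbb Z\times\mathbb R$. Fix $H_1>b+1$. For $H\ge H_1$, let $u_n(H)$,
$n\ne0$, be the Fourier coefficients of $u$. They decay at infinity.

\emph{Step 1: monotonicity.} Put
\[
\mc E_n(H)=|u_n'|^2+(\mu W-\kappa_n^2)|u_n|^2,\qquad \mc E=\sum_n\mc E_n .
\]
Since $\mc E_n'=\mu W'|u_n|^2$, we have
\begin{equation}\label{e:energy}
\mc E_n(H)=2\eps\mu\int_H^\infty W^{3/2}|u_n|^2\ge0 .
\end{equation}
Trivialize $\{H\le H_1\}$ analytically up to $\eps=0$, and $\{H\ge H_1\}$ by the
coordinates $x$ and $y/(\eps^{-1}+H_1)$. On the latter region, a change of $\eps$
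dilates $H-H_1$ at the logarithmic rate $-1/\eps+O(1)$ and multiplies $W$ by a
constant at the rate $O(1)$. So~\eqref{e:HF} gives
\[
\eps\dot\mu=\int_{H>H_1}\big(u_H^2-u_x^2+\mu Wu^2\big)+O(\eps\mu)
=\int_{H_1}^\infty\mc E\,dH+O(\eps\mu).
\]
Hence $e^{C\eps}\mu$ is increasing, and $\mu$ has a limit $\mu_0\ge0$ as
$\eps\to0$. Along some sequence $\eps\to0$, to which we now restrict,
\begin{equation}\label{e:small}
\int_{H_1}^\infty\mc E\,dH\to0 .
\end{equation}

\emph{Step 2: the limit.} Let $\mc N^2=\int_{H<H_1+1}u^2$. We claim that
\begin{equation}\label{e:lower}
\mc N^2\ge c\eps .
\end{equation}
Let $m=\int_{H>H_1}Wu^2$. Since the constant term vanishes,
$m\le\int_{H>H_1}u^2\le C\mu$. H\"older's inequality and~\eqref{e:energy} give
\[
\mc E(H_1)\ge c\eps\mu\cdot m^{3/2}\mu^{-1/2}\ge c\eps m^2 .
\]
Interior elliptic estimates give $\mc E(H_1)\le C\mc N^2$, and we have
$1\le m+C\mc N^2$. This proves~\eqref{e:lower}.

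If $\kappa_n^2>\mu_0$, then $|u_n|$ is decreasing on $H\ge H_1$ for small $\eps$.
The finitely many other modes are controlled on bounded intervals by their Cauchy
data at $H_1$. Thus $u/\mc N$ is bounded in $L^2$ on each region $\{H<H_2\}$, and
by the equation it is bounded in $H^1$ there. A subsequence converges, weakly in
$H^1$ and strongly in $L^2$ on these regions, to a function $u_*\ne0$. The pairing
conditions extend $u_*$ to a weak, hence smooth, solution on the whole cylinder:
\[
-(\pl_x^2+\pl_H^2)u_*=\mu_0u_*,\qquad u_*(-x,-H)=\sigma u_*(x,H).
\]

The zero mode of $u_*$ vanishes. The modes with $\kappa_n^2>\mu_0$ are bounded as
$H\to+\infty$, and by symmetry as $H\to-\infty$, so they vanish.

Now let $0<\kappa_n^2<\mu_0$. On $[H_1,c/\eps]$ we have $\mu W-\kappa_n^2\ge c$,
and therefore $\mc E_n'\ge-C\eps\mc E_n$. So
$\int\mc E_n\,dH\ge c\,\mc E_n(H_1)/\eps$. By~\eqref{e:small}
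and~\eqref{e:lower}, $\mc E_n(H_1)=o(\mc N^2)$. These modes of $u_*$ vanish too.

It follows that $\mu_0=\kappa^2$ with $\kappa\in2\pi\mathbb N$, $\kappa>0$, and
\[
u_*=(A+BH)\cos\kappa x+(C+DH)\sin\kappa x .
\]
The coefficients of $\cos\kappa x$ and $\sin\kappa x$ in $u$ are decaying solutions
of the same equation. Their Wronskian is zero, which gives $AD=BC$ in the limit.
By the symmetry, $u_*$ is therefore a nonzero multiple of
\begin{equation}\label{e:list}
\cos\kappa x\ \text{ or }\ H\sin\kappa x\quad(\sigma=1),\qquad
\sin\kappa x\ \text{ or }\ H\cos\kappa x\quad(\sigma=-1).
\end{equation}

\emph{Step 3: the constant term.} The next identity plays the role of the Fermi
golden rule of~\cite{PS}. Write $\la=1/4+t^2$, so that $\eps t\to\kappa$. Let
$\gamma=\cos$ if $\sigma=1$ and $\gamma=\sin$ if $\sigma=-1$. Put
\[
\eta=\log(y/\sqrt\omega),\qquad \psi=e^{\eta/2}\gamma(t\eta),\qquad
\psi_j=\psi-\sigma\,\psi\circ\iota_j .
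\]
The function $\psi$ depends only on $y$ and solves the same equation as $u$.

The restrictions of $\psi_j$ to $e_j$ agree at the vertices. They define a
Lipschitz function of $x$, which we multiply by a fixed cutoff in $H$ to get a
function $\tilde\psi$ supported in $H<H_1$ and equal to $\psi_j$ on $e_j$. Let
\[
\mc B(u,f)=\int_{\Omega\cap\{H<H_1+1\}}(\nabla u\cdot\nabla f-\mu Wuf).
\]
The function $\psi-\tilde\psi/2$ satisfies the pairing conditions. It depends only
on $H$ for $H\ge H_1$, where $u$ has zero constant term. Hence
$\mc B(u,\psi-\tilde\psi/2)=0$.

On the other hand, $\iota_j$ preserves $e_j$ and reverses its outer normal $n$.
So Green's formula gives
\[
\mc B(u,\psi)=\sum_j\int_{e_j}u\,\pl_n\psi=\frac12\sum_j\int_{e_j}u\,\pl_n\psi_j .
\]
Therefore
\begin{equation}\label{e:exact}
\sum_j\int_{e_j}u\,\pl_n\psi_j=\mc B(u,\tilde\psi).
\end{equation}

Put $P_j(x)=(x-x_{j-1})(x_j-x)$. By~\eqref{e:iota}, with all derivatives on
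bounded sets of $(x,H)$,
\[
\eta=\eps H+O(\eps^2),\qquad
\eta+\eta\circ\iota_j=\log\frac{R_j^2}{\omega}
-\log\Big(1+\frac{(x-c_j)^2}{y^2}\Big)=\eps^2P_j(x)+O(\eps^3).
\]
With $\psi_*(H)=\gamma(\kappa H)$, Taylor's formula now shows that
\[
\psi_j/\eps\to\Psi_j:=H\psi_*(H)+P_j(x)\psi_*'(H)
\]
smoothly on bounded sets. Divide~\eqref{e:exact} by $\eps\mc N$ and pass to the
limit. Green's formula for $u_*$ gives
\begin{equation}\label{e:I}
I(b):=\sum_{j=1}^2\int_{e_j}\beta_j=0,
\end{equation}
where the $e_j$ are the limiting segments, oriented from left to right, and
\[
\beta_j=(u_*\pl_H\Psi_j-\Psi_j\pl_Hu_*)\,dx+(\Psi_j\pl_xu_*-u_*\pl_x\Psi_j)\,dH .
\]

\emph{Step 4: nonvanishing.} Fix $\kappa$ and one of the functions~\eqref{e:list},
and regard $I$ as a real analytic function of $b$. The forms $\beta_j$ do not
depend on $b$. They are closed, because $u_*$ and $\Psi_j$ both solve
$-(\pl_x^2+\pl_H^2)f=\kappa^2f$. Only the endpoints therefore contribute to
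$I'(b)$.

At each vertex $P_1$ and $P_2$ vanish, so $\Psi_1=\Psi_2$. Moreover
$P_1'(a)-P_2'(a)=-1$ and $P_1'(-a)-P_2'(1-a)=1$. Hence
\[
I'(b)=u_*(a,b)\psi_*'(b)-u_*(-a,-b)\psi_*'(-b)=2u_*(a,b)\psi_*'(b).
\]
Since $a$ is irrational, this is not identically zero. Thus $I$ has countably many
zeros. There are countably many choices of $\kappa$ and of a function
in~\eqref{e:list}, so~\eqref{e:I} restricts $b$ to a countable set.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:main}}
Suppose that every surface in $\mc T_{1,2}$ has a cusp form. By
Proposition~\ref{l:cone}, so does $Y(\omega,\rho)$ for all $\omega>0$ and
$1<\rho<\rho_0$. For any $b>0$ and small $\eps$, the surface $Y_\eps$ is of this
form, since $\rho=(1+\eps b)/(1-\eps b)$. This contradicts
Proposition~\ref{l:collapse}. Hence some $M_*\in\mc T_{1,2}$ has no cusp form.

Let $\mc S\subset\mc T_{1,2}$ be the set of surfaces which have one. By the
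compactness used in Lemma~\ref{l:branch}, the set of surfaces with a cusp form of
eigenvalue at most $N$ is closed. So $\mc S$ is a countable union of closed sets.
By Lemma~\ref{l:branch}, every line through $M_*$ meets $\mc S$ in a countable
set. Integration in polar coordinates shows that $\mc S$ has measure zero. Each of
the closed sets then has empty interior, and $\mc S$ is meagre. \qed

\subsection{Proof of Theorem~\ref{t:limits}}
As $M$ has no cusp forms, the spectral projector of $\Delta$ onto
$[1/4,1/4+T^2]$ has the kernel
\[
\frac1{2\pi}\int_0^T\sum_jE_j(t;z)\overline{E_j(t;z')}\,dt ,
\]
see~\cite{Iw}. By the local Weyl law, its restriction to the diagonal is asymptotic
to $T^2/(4\pi)$, uniformly on compact sets. Integrating against $\chi$ gives
$\int_0^Tw\,dt\sim T^2/2$.

Zelditch's theorem~\cite{Ze} (see also~\cite{BZ}) implies that, on any hyperbolic
surface of finite area, $\int_0^T|\mc W_t(B)|\,dt=o(T^2)$ for each compactly
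supported $B$ of order zero with $\int\sigma_B\,d\mu_L=0$. It remains to take
$B=A-\big(\int\sigma_A\,d\mu_L\big)\chi$. \qed

\begin{thebibliography}{CdV}

\bibitem[BZ]{BZ} Y.~Bonthonneau and S.~Zelditch, \emph{Quantum ergodicity for
Eisenstein functions}, C. R. Math. \textbf{354} (2016).

\bibitem[CdV]{CdV} Y.~Colin de Verdi\`ere, \emph{Pseudo-laplaciens II}, Ann.
Inst. Fourier \textbf{33} (1983).

\bibitem[Dy]{Dy} S.~Dyatlov, \emph{Microlocal limits of Eisenstein functions away
from the unitarity axis}, J. Spectr. Theory \textbf{2} (2012).

\bibitem[DG]{DG} S.~Dyatlov and C.~Guillarmou, \emph{Microlocal limits of plane
waves and Eisenstein functions}, arXiv:1204.1305.

\bibitem[GN]{GN} C.~Guillarmou and F.~Naud, \emph{Equidistribution of Eisenstein
series on convex co-compact hyperbolic manifolds}, arXiv:1107.2655.

\bibitem[HJ]{HJ} L.~Hillairet and C.~Judge, \emph{Hyperbolic triangles without
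embedded eigenvalues}, Ann. of Math. \textbf{187} (2018).

\bibitem[Hu]{Hu} M.~N.~Huxley, \emph{Introduction to Kloostermania}, Banach
Center Publ. \textbf{17} (1985).

\bibitem[In]{In} M.~Ingremeau, \emph{Semiclassical limits of distorted plane waves
in chaotic scattering without a pressure condition}, arXiv:1706.07691.

\bibitem[Iw]{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd
ed., AMS, 2002.

\bibitem[Ja]{Ja} D.~Jakobson, \emph{Quantum unique ergodicity for Eisenstein
series on $PSL_2(\mathbb Z)\backslash PSL_2(\mathbb R)$}, Ann. Inst. Fourier
\textbf{44} (1994).

\bibitem[J1]{J1} C.~Judge, \emph{On the existence of Maass cusp forms on
hyperbolic surfaces with cone points}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[J2]{J2} C.~Judge, \emph{Tracking eigenvalues to the frontier of moduli
space II}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[Ka]{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd
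ed., Springer, 1976.

\bibitem[LR]{LR} M.~Loday-Richaud, \emph{Divergent series, summability and
resurgence II}, Lecture Notes in Math. \textbf{2154}, Springer, 2016.

\bibitem[Lu]{Lu} W.~Luo, \emph{Nonvanishing of $L$-values and the Weyl law}, Ann.
of Math. \textbf{154} (2001).

\bibitem[LS]{LS} W.~Luo and P.~Sarnak, \emph{Quantum ergodicity of eigenfunctions
on $PSL_2(\mathbb Z)\backslash\mathbb H^2$}, Publ. Math. IH\'ES \textbf{81} (1995).

\bibitem[Ot]{Ot} J.-P.~Otal, \emph{Three topological properties of small
eigenfunctions on hyperbolic surfaces}, in Geometry and dynamics of groups and
spaces, Progr. Math. \textbf{265}, Birkh\"auser, 2008.

\bibitem[PS]{PS} R.~Phillips and P.~Sarnak, \emph{On cusp forms for co-finite
subgroups of $PSL(2,\mathbb R)$}, Invent. Math. \textbf{80} (1985).

\bibitem[Sa]{Sa} P.~Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer.
Math. Soc. \textbf{40} (2003).

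\bibitem[W1]{W1} S.~Wolpert, \emph{Spectral limits for hyperbolic surfaces I,
II}, Invent. Math. \textbf{108} (1992).

\bibitem[W2]{W2} S.~Wolpert, \emph{Disappearance of cusp forms in special
families}, Ann. of Math. \textbf{139} (1994).

\bibitem[Ze]{Ze} S.~Zelditch, \emph{Mean Lindel\"of hypothesis and
equidistribution of cusp forms and Eisenstein series}, J. Funct. Anal.
\textbf{97} (1991).

\end{thebibliography}

\end{document}
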